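\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\RP}{\mathbb R^+}
\newcommand{\pa}{\partial}
\newcommand{\bpa}{\bar\partial}
\newcommand{\na}{\nabla}
\newcommand{\MD}{\mathcal D}
\newcommand{\bd}{\mathbf d}
\newcommand{\bn}{\mathbf n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\vt}{\vartheta}
\newcommand{\La}{\Lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\KW}{\mathrm{KW}}
\newcommand{\Xf}{X^{\mathrm{far}}}
\newcommand{\Xa}{X^{\mathrm{app}}}
\newcommand{\Cc}{\mathcal C_c^\infty}
\newcommand{\jR}{\langle R\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\lk}{lk}
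\DeclareMathOperator{\rot}{rot}

\begin{document}
\title[Kapustin--Witten solutions for arbitrary links]{The Kapustin--Witten Equations with a Singularity along an Arbitrary Link}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Kapustin--Witten equations on $\RR^3\times\RP$ with the generalized Nahm pole boundary condition along any smooth link, with any weights, when the gauge symmetry is broken strongly enough at infinity. We obtain one nondegenerate solution for each orientation of the link. Their instanton numbers are given by linking and rotation numbers, and for weight one they are the exponents of the corresponding terms in the state sum for the Jones polynomial. This confirms part of a prediction of Gaiotto and Witten. We also solve the extended Bogomolny equations on $\CC\times\RP$ with one knot singularity and complex symmetry breaking.
\end{abstract}
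\maketitle

\section{Introduction}

Witten \cite{W} has conjectured that the Jones polynomial of a link $K\subset\RR^3$ counts the solutions of the Kapustin--Witten equations
\begin{equation}\label{KW}
F_A-\phi\wedge\phi+\star d_A\phi=0,\qquad d_A^*\phi=0
\end{equation}
on $M=\RR^3\times\RP_y$. The solutions have a Nahm pole at $y=0$ and a further singularity along $K\times\{0\}$, specified by a positive integer weight on each component. A solution with instanton number $P$ should contribute $\pm q^P$.

Mazzeo and Witten \cite{MW1,MW2} proved that this boundary problem is elliptic. In the absence of knots there is a gluing theorem of He \cite{He} and an analysis of sequences of solutions by Taubes \cite{T2}. The known existence theorems with knots come from dimensional reduction to the extended Bogomolny equations. He and Mazzeo solved the reduced equations on $\Sigma\times\RP$ and $\CC\times\RP$ in \cite{HM1,HM2}, and used this to classify solutions on $S^1\times\Sigma\times\RP$ in \cite{HM3}. Further solutions over $\CC$ are due to Taubes \cite{T4}, Dimakis \cite{D1,D2} and Sun \cite{S}. In all of these papers the link consists of parallel lines or circles. Bleher \cite{B} proposes an adiabatic approach to braids. We know of no earlier construction of a solution for a nontrivial knot; see also the comments on the conjecture in \cite{P}. The purpose of this paper is to construct solutions for every link.

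We use the form of the conjecture studied by Gaiotto and Witten \cite{GW}. There the Higgs field tends at infinity to a constant abelian one-form, determined by a vector $a\in\RR^3$. More precisely, the fields approach an explicit solution $V(a)$ of Nahm's equations, recalled in Section 3. The count is expected not to depend on $a$. We take $a=\La\bn$, where $\bn$ is a unit vector, and the gauge group is $SO(3)$. Our main result is the following.

\begin{theorem}\label{main}
Let $K=K_1\cup\dots\cup K_N\subset\RR^3$ be a smooth link with weights $k_1,\dots,k_N\geq1$. Let $\bn$ be a unit vector which is nowhere tangent to $K$. For all sufficiently large $\La$ and each orientation $o$ of $K$, there is a smooth solution $X_o$ of \eqref{KW} on $M$ which satisfies the generalized Nahm pole boundary condition along $K$ with these weights, and which is asymptotic to $V(\La\bn)$. These $2^N$ solutions are nondegenerate and pairwise gauge inequivalent.
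\end{theorem}

Almost every $\bn$ satisfies the hypothesis. By scaling, one may equally fix any nonzero amount of symmetry breaking and enlarge the link. Nondegeneracy means that the gauged linearization is invertible, in the sense of Section 2.

Differences of instanton numbers are integers and need no choice of framing. Let $\rot(K_j)$ be the rotation number of the projection of $K_j$ to the plane $\bn^\perp$, oriented by $\bn$.

\begin{theorem}\label{inst}
Up to the overall sign convention for $P$ and a constant independent of $o$,
\[
P(X_o)=\frac12\sum_jk_j\rot(K_j)+\frac12\sum_{i<j}k_ik_j\lk(K_i,K_j),
\]
where the right side is computed with the orientation $o$.
\end{theorem}

To compare this with the Jones polynomial, let all weights equal $1$ and suppose that the projection is a link diagram, with writhe $\mathrm{wr}(o)$ and total rotation number $\rot(o)$. Then $P(X_o)=\frac14\mathrm{wr}(o)+\frac12\rot(o)$ up to a constant. Expand the Kauffman bracket \cite{K} in the variable $q^{1/4}$, and regard the value $-q^{1/2}-q^{-1/2}$ of a circle as a sum over its two orientations. The oriented resolution of $o$ contributes $\pm q^{\mathrm{wr}(o)/4+\rot(o)/2}$. So our solutions have exactly the exponents of these terms. For a diagram without crossings there are no other terms, and $\sum_oq^{P(X_o)}$ is $(q^{1/2}+q^{-1/2})^N$ up to a power of $q$.

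We do not prove Witten's conjecture. We do not define the signs, and we do not claim to have found all solutions. The other terms of the state sum are expected to come from solutions with a monopole string between the two strands at a crossing.

The picture behind both theorems is due to Gaiotto and Witten \cite[\S6]{GW}: for strong symmetry breaking, a solution should look like a Dirac monopole along the link. To make this into a proof we first need a model for a straight strand which is not parallel to $\bn$. This is the case of \emph{complex} symmetry breaking for the extended Bogomolny equations. The case of no symmetry breaking is treated in \cite[\S6]{HM1}, and the real case in \cite{S}, where the complex case is left open. We construct the model in Section 4, and use it to build approximate solutions in Section 5.

The main work is to invert the linearization uniformly in $\La$, which is done in Section 6. There is no spectral gap, because the abelian fields are massless. The linear theory at the knot model has been studied in \cite{MW2,T3}, but we prove what we need directly. Section 7 completes the construction by an $L^2$--$L^4$ iteration in the manner of Taubes \cite{T1}, and Section 8 computes the instanton numbers.

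\section{Preliminaries}

We put $\ell=\min(y,1)$ and fix a smooth cutoff $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. The norm $\|\cdot\|$ is the $L^2$ norm, and $\Cc$ refers to compact support in $\{y>0\}$. Implied constants are independent of $\La$ unless we say otherwise.

We identify $\mathfrak g=\mathfrak{su}(2)$ with $\RR^3$ by an orthonormal basis with $[t_1,t_2]=t_3$ and its cyclic permutations. We take
\[
t_0=-it_1=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad t_+=t_2-it_3=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad t_-=t_+^\dagger,
\]
and write $v=v^+t_++v^0t_0+v^-t_-$ for $v\in\mathfrak g_\CC$. Gauge transformations act by $\gamma\cdot A=\gamma A\gamma^{-1}-d\gamma\,\gamma^{-1}$.

\subsection{The Linearized Equations}
In components, \eqref{KW} consists of $\sum_i\na_i\phi_i+\na_y\phi_y=0$ and the cyclic permutations of
\[
F_{23}-[\phi_2,\phi_3]-\na_y\phi_1+\na_1\phi_y=0,\qquad F_{1y}+\na_2\phi_3-\na_3\phi_2-[\phi_1,\phi_y]=0 .
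\]
These are a reduction of the $G_2$ monopole equations, cf.\ \cite{C}. Indeed, set $\na_{i'}=\ad\phi_i$ and $F_{jk}=[\na_j,\na_k]$ for $j,k\in\{1,2,3,y,1',2',3'\}$. The equations for $X=(A,\phi)$ become $\KW(X)_j:=\sum_{k<l}\Upsilon_{jkl}F_{kl}+\na_j\phi_y=0$, where
\[
\Upsilon=e^{123}-e^{12'3'}-e^{1'23'}-e^{1'2'3}+e^y\wedge(e^{11'}+e^{22'}+e^{33'}).
\]
From now on $\na$ has these seven components, so that $|\na\psi|^2=|\na_A\psi|^2+\sum_i|[\phi_i,\psi]|^2$.

Suppose that $X$ has $\phi_y=0$. A perturbation $\psi$ takes values in $\RR^8\otimes\mathfrak g$. Together with the gauge condition $-\sum_j\na_j\psi_j=0$, the equations for $X+\psi$ are
\begin{equation}\label{pert}
\KW(X)+L_X\psi+Q(\psi,\psi)=0 .
\end{equation}
Here $Q$ is a constant symmetric bilinear map, and $L_X=\sum_j\Gamma_j\na_j$ is the seven-dimensional Dirac operator. The $\Gamma_j$ are anticommuting skew matrices with square $-1$, so $L=L_X$ is symmetric. For $\psi\in\Cc$ we have the Weitzenb\"ock formula
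\begin{equation}\label{weitz}
\|L\psi\|^2=\|\na\psi\|^2+\langle\mathcal F\psi,\psi\rangle,\qquad |\mathcal F|\ls\textstyle\sum|F_{jk}|,
\end{equation}
and the Hardy and Sobolev inequalities $\|\psi/y\|+\|\psi\|_{L^4}\ls\|\na\psi\|$. If $\sum\chi_j^2=1$, then
\begin{equation}\label{ims}
\textstyle\sum\|L(\chi_j\psi)\|^2=\|L\psi\|^2+\sum\big\||d\chi_j|\,\psi\big\|^2 .
\end{equation}

We call $X$ \emph{nondegenerate} if $\|\psi\|_{L^4}\ls\|L\psi\|$ on $\Cc$ and $L(\Cc)$ is dense in $L^2$. In that case the completion $\mathcal H$ of $\Cc$ in the norm $\|L\psi\|$ lies in $L^4$, and $L:\mathcal H\to L^2$ is an isomorphism.

\subsection{Hermitian Geometry}
Let $X$ be independent of $x^1$, with $A_1=\phi_y=0$. Write $z=x^2+ix^3=re^{i\theta}$ and $R=\sqrt{r^2+y^2}$. As in \cite{W,HM1}, set
\[
\MD_1=\na_2+i\na_3,\qquad \MD_2=\ad\Phi,\quad\Phi=\phi_2-i\phi_3,\qquad\MD_3=\na_y-i\ad\phi_1 .
\]
Then \eqref{KW} reduces to the extended Bogomolny equations on $\CC\times\RP$,
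\[
[\MD_i,\MD_j]=0,\qquad \mu(X):=\textstyle\sum_i[\MD_i,\MD_i^\dagger]=0 .
\]

At a solution, define $(\bd v)_i=\MD_iv$, and $(\bd\xi)_{ij}=\MD_i\xi_j-\MD_j\xi_i$ for a triple $\xi$. Then $\bd^2=0$ and $\bd^*\bd v=\na^*\na v$. We write a perturbation as $\psi=(\sigma,\xi)$, where $\sigma$ is the variation of $\phi_y-iA_1$ and $\xi_i$ that of $\MD_i$. Then $L=\Gamma_1\pa_1+L'$, where
\[
L'(\sigma,\xi)=(\bd^*\xi,\ \bd\sigma+\bar*\,\bd\xi).
\]
Here $\bar*$ is the antilinear Hodge isometry of $\CC^3$, and $\bd^*\bar*\,\bd=0$. Consequently, on $\Cc$,
\begin{equation}\label{split}
\|L\psi\|^2=\|\pa_1\psi\|^2+\|L'\psi\|^2,\qquad\|L'\psi\|^2=\|\na\sigma\|^2+\|\bd\xi\|^2+\|\bd^*\xi\|^2 .
\end{equation}

The commutation equations are invariant under $SL(2,\CC)$-valued gauge transformations $G$. We always take $G$ upper triangular with positive diagonal, so that it is equivalent to the Hermitian metric $G^\dagger G$. If $X$ satisfies the commutation equations on a domain $U$, then $\mu(G\cdot X)=0$ is the Hermitian Yang--Mills equation for a $T^3$-invariant metric on the flat K\"ahler manifold $U\times T^3$. We use three standard facts.

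\begin{itemize}
\item[(H1)] If $U$ is compact with smooth nonempty boundary, there is a unique $G$ with $\mu(G\cdot X)=0$ and $G=1$ on $\pa U$ (Donaldson \cite{Do}).
\item[(H2)] Suppose that $X$ has bounded derivatives on a unit ball, that $G$ is bounded, and that $\mu(G\cdot X)=0$. Then all derivatives of $G$ are bounded on smaller balls (Bando--Siu \cite{BS}). If $G'$ also has bounded derivatives, the difference of the metrics solves a linear elliptic system. So on smaller balls $\|G-G'\|_{C^j}$ is controlled by $\|G-G'\|_{C^0}+\|\mu(G'\cdot X)\|_{C^j}$.
\item[(H3)] The hyperbolic distance $\delta$ between the metrics of any $G$ and $G'$ satisfies $-\Delta\delta\ls|\mu(G\cdot X)|+|\mu(G'\cdot X)|$ weakly.
\end{itemize}
For (H3), the derivative of $\mu$ in a Hermitian direction $v$ is a positive multiple of $\na^*\na v$. One integrates Kato's inequality along the geodesic between the metrics.

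We shall use the holomorphic data $(2\bpa,\ \Phi_0,\ \pa_y)$, where
\[
\Phi_0=ct_0+z^kt_+,\qquad c\geq0 .
\]
Let $X(u,w)$ be its transform by $e^{ut_0}e^{wt_+}$, with $u$ real; similar coordinates are used in \cite{S}. We call this the \emph{triangular gauge}. With $P_1=2e^u\bpa w$, $P_3=e^u\pa_yw$ and $\nu=e^u(z^k-cw)$, we have
\begin{equation}\label{tri}
A_2+iA_3=-2\bpa u\,t_0-P_1t_+,\qquad\Phi=ct_0+\nu t_+,\qquad A_y-i\phi_1=-\pa_yu\,t_0-P_3t_+,
\end{equation}
and the Hermitian matrix $\mu$ has components
\begin{equation}\label{mu}
\tfrac12\mu^0=-\Delta u+|P_1|^2+|P_3|^2+|\nu|^2,\qquad-\mu^+=e^{-u}\big(2\pa_z(e^uP_1)+\pa_y(e^uP_3)\big)+c\nu .
\end{equation}

\section{Boundary Conditions}

\subsection{The Knot Singularity}
Witten's model \cite{W} of weight $k\geq0$ is $W_k=X(U_k,0)$ with $c=0$, where
\[
e^{U_k}=\frac{2(k+1)}{(R+y)^{k+1}-(R-y)^{k+1}}\asymp\frac1{yR^k}.
\]
In particular $W_0$ is the Nahm pole $A=0$, $\phi_i=t_i/y$. Put $\tau=\exp(k\theta t_1)\in SO(3)$. For $W_k$, the fields $RA$ and $y\phi$ are homogeneous of degree $0$ and smooth up to $y=0$ away from the origin, and $y\phi_i=\tau t_i$ at $y=0$.

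The next definition is that of \cite{MW2,HM1}.

\begin{definition}\label{defNP}
A pair $X$ satisfies the generalized Nahm pole boundary condition along $K$ if, near each boundary point and in some gauge, it differs from a model by $O(y^{-1+\epsilon})$ for some $\epsilon>0$, with the same bound for all derivatives $(y\pa)^j$. Off $K$ the model is $W_0$. On $K_j$ it is $W_{k_j}$, placed on each normal half-space.
\end{definition}

\subsection{Symmetry Breaking}
For $a\in\RR^3\setminus\{0\}$ put
\[
m=|a|,\qquad f=m\coth my,\qquad g=m/\sinh my .
\]
The vacuum $V(a)$ has $A=0$ and $\phi(v)=fv^\parallel+gv^\perp\in\RR^3=\mathfrak g$, where $v=v^\parallel+v^\perp$ is the splitting with respect to $a$. It solves \eqref{KW}, since $f'=-g^2$ and $g'=-fg$. Also $V(a)-W_0=O(y)$, smoothly in $a$.

\begin{definition}\label{definf}
A pair $X$ is asymptotic to $V(a)$ if, in some gauge outside a bounded set, $\ell\,|X-V(a)|\to0$ as $|(x,y)|\to\infty$.
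\end{definition}

We need the vacuum in triangular gauge. Let $a=(\lambda,0,c)$ with $c>0$, take $k=0$, and define $X_V=X(u_V,w_V)$ by
\[
u_V=-\lambda y+\log(\lambda+f),\qquad 1-cw_V=ge^{-u_V}.
\]
Using $f^2-g^2=\lambda^2+c^2$, we find that $\nu=g$ and $P_3=p:=cg/(\lambda+f)$, and that
\begin{equation}\label{ode}
u_V''=p^2+g^2,\qquad p'+u_V'p+cg=0 .
\end{equation}
Thus $\mu(X_V)=0$.

Let $\zeta(y)$ solve $\zeta'=-m\sin\zeta$, where $\zeta(0)\in(0,\pi)$ is the angle between $a$ and the $x^1$-axis. Then $\zeta=O(e^{-my})$, $m\sin\zeta=p$ and $m\cos\zeta=(\lambda f+m^2)/(\lambda+f)$. By \eqref{tri}, $X_V$ has $A=\zeta't_2\,dy$ and
\[
\phi(a/m)=f(\cos\zeta\,t_1+\sin\zeta\,t_3),\quad\phi_2=gt_2,\quad\phi\big((-c,0,\lambda)/m\big)=g(-\sin\zeta\,t_1+\cos\zeta\,t_3).
\]
Hence
\begin{equation}\label{zeta}
\exp(\zeta t_2)\cdot X_V=\exp(\zeta(0)t_2)\cdot V(a).
\end{equation}

\section{Solutions on $\CC\times\RP$ with Complex Symmetry Breaking}

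Let $\vt$ range over a compact subinterval of $(0,\pi)$, and put $c=\sin\vt$. We seek a solution $S_\vt$ with a knot singularity of weight $k$ at the origin, whose Higgs field tends to $t_1\otimes(\cos\vt,0,\sin\vt)$ as $y\to\infty$. For $k=0$ we take $S_\vt=X_V$. Estimates of smooth fields in this section also hold for their derivatives $(\ell\pa)^j$.

Our barriers are $\beta_\kappa=y^{4/5}\jR^{-\kappa}$, where $\jR^2=1+R^2$. For $0\leq\kappa\leq2$,
\begin{equation}\label{barrier}
\Delta\beta_\kappa\leq-\tfrac4{25}y^{-2}\beta_\kappa+\kappa(\kappa-\tfrac{13}5)\jR^{-2}\beta_\kappa\leq-\tfrac4{25}y^{-2}\beta_\kappa .
\end{equation}

\subsection{An Approximate Solution}
Fix a large $R_0$. For $R\geq R_0$ we evaluate the vacuum quantities at the variable parameter $\lambda=\cos\vt+k/R$, and set
\[
\hat u=-y\cos\vt-k\log(R+y)+\log(\lambda+f),\qquad\hat w=z^kw_V .
\]
Use $\chi(R/R_0)$ to interpolate between this pair and $(U_k,0)$ near the origin. Let $\hat S_\vt$ be the resulting field $X(u,w)$. Put
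\[
\alpha_k=-k(1-y/R)\,d\theta,\qquad\Theta=\Big(\frac{ze^{y/R}}{R+y}\Big)^k .
\]
Since $\pa_y\Theta=-ky^2R^{-3}\Theta$, we have $\Theta=e^{ik\theta}+O(y^3/R^3)$.

\begin{lemma}\label{hatS}
The following estimates hold, and persist under differentiation in $\vt$.

(i) For $R\geq2R_0$, $\hat S_\vt=X_V^\Theta+\alpha_kt_1+O(R^{-2})$. Here $X_V^\Theta$ is the vacuum field \eqref{tri} at the parameter $\lambda$, with its $t_+$ components multiplied by $\Theta$.

(ii) Everywhere, $\hat S_\vt-W_k=O(1)$ and $|\mu(\hat S_\vt)|\ls y^{-2}\beta_2$. For $y\geq1$ the off-diagonal part of $\hat S_\vt$ is $O(e^{-y/2})$.
\end{lemma}

\begin{proof}
Let $R\geq2R_0$, and write $\hat u=u_1+\tilde u$ with $\tilde u=\log(\lambda+f)$. The functions $u_1$ and $\lambda$ are harmonic, $\pa_yu_1=-\lambda$, and $r\pa_ru_1\,d\theta=\alpha_k$. Since $z^ke^{\hat u}=\Theta e^{u_V}$,
\[
\nu=\Theta g,\qquad P_1=2\Theta p_1\bpa\lambda,\qquad P_3=\Theta(p+p_1\pa_y\lambda),\qquad p_1:=e^{u_V}\pa_\lambda w_V=O(\ell e^{-y/2}).
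\]
As $\pa_\lambda\tilde u$ is bounded and $|d\lambda|=k/R^2$, this gives (i). Next,
\[
\Delta\hat u=\tilde u_{yy}+2\tilde u_{y\lambda}\pa_y\lambda+\tilde u_{\lambda\lambda}|d\lambda|^2=p^2+g^2+O(R^{-2}e^{-y/2}+R^{-4}).
\]
From \eqref{mu}, \eqref{ode} and the properties of $\Theta$, we get $|\mu|\ls R^{-2}e^{-y/2}+R^{-4}\ls y^{-2}\beta_2$.

On $R_0\leq R\leq2R_0$, the functions $\hat u-U_k$ and $\hat w$ are smooth up to $y=0$ and are $O(y^2)$. So $\mu=O(1/y)$ on $R\leq2R_0$ by \eqref{mu}. The remaining assertions can be read from \eqref{tri}.
\end{proof}

\subsection{Existence}
Call a field on $\CC\times\RP$ \emph{equivariant} if rotating $z$ by a constant angle $\theta_0$ acts on it as the gauge transformation $\exp(k\theta_0t_1)$. Here the $\phi_i$ are treated as scalars. Both $W_k$ and $\hat S_\vt$ are equivariant.

\begin{proposition}\label{strand}
There is an equivariant solution $S_\vt=G_\vt\cdot\hat S_\vt$ of the extended Bogomolny equations, with $G_\vt$ bounded, such that $\Xi_\vt=S_\vt-\hat S_\vt$ satisfies
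\begin{equation}\label{Xi}
|\Xi_\vt|\ls\ell^{-1/5}\jR^{-6/5},\qquad|\Xi_\vt-\Xi_{\vt'}|\ls|\vt-\vt'|\,\ell^{-1/5}\jR^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Apply (H1) on an exhaustion by rotation invariant domains. The solutions are equivariant by uniqueness. By (H3), \eqref{barrier} and the maximum principle, they satisfy $|G-1|\ls\beta_2$ uniformly. Now use (H2) on balls of radius $\ell/2$, rescaled to unit size. A subsequence converges to a solution $G_\vt$ with $|(\ell\pa)^j(G_\vt-1)|\ls\beta_2$. Hence $|\Xi_\vt|\ls\beta_2/\ell$, which gives the first estimate.

For the second, we first show that $G_\vt$ is almost diagonal for large $y$. The Higgs field $\Phi=ct_0+\nu t_+$ of $S_\vt$ satisfies $\bd\Phi=0$, so $\na^*\na\Phi=0$. Therefore
\[
\Delta|\nu|^2=\tfrac12\Delta|\Phi|^2=|\na\Phi|^2\geq\tfrac12|[\Phi,\Phi^\dagger]|^2\geq2c^2|\nu|^2 .
\]
Since $\nu$ is bounded on $y\geq1$, it decays exponentially in $y$, uniformly in $z$. Write $G_\vt=e^{u't_0}e^{w't_+}$. Then $\nu=e^{u'}(\hat\nu-cw')$, where $\hat\nu$ belongs to $\hat S_\vt$. So $w'$ decays exponentially, and by interpolation so do its derivatives.

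Consider $\mu(G_\vt\cdot\hat S_{\vt'})-\mu(\hat S_{\vt'})$ as a function of $\vt'$. Its derivative is $O(\ell^{-2}\beta_2)$. For $y\geq1$ the derivative is also $O(e^{-\epsilon y})$. Indeed, if the off-diagonal parts are discarded, the expression equals $-2\Delta u'\,t_0$, which does not involve $\vt'$. Combining these bounds with Lemma \ref{hatS} gives
\[
|\mu(G_\vt\cdot\hat S_{\vt'})|\ls|\vt-\vt'|\,y^{-2}\beta_{9/5}.
\]
Both $G_\vt$ and $G_{\vt'}$ tend to $1$ at the boundary and at infinity. So (H3) and \eqref{barrier} give $|G_\vt-G_{\vt'}|\ls|\vt-\vt'|\beta_{9/5}$. By (H2) the same bound holds for the derivatives $(\ell\pa)^j$, and the second estimate follows.
\end{proof}

\section{Approximate Solutions}

We now fix the orientation and dilate by $\La$. Thus the vacuum is $V(\bn)$, and $K$ denotes the dilated link. Let $r$ be the distance to $K$ in $\RR^3$, let $R=\sqrt{r^2+y^2}$, and put
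\[
\rho=\La^{5/6}.
\]

Along a component of weight $k$, with arclength $s$, there is a unique positive orthonormal frame $E_1,E_2,E_3$ such that $E_1$ is the oriented tangent and
\[
\bn=\cos\vt\,E_1+\sin\vt\,E_3,\qquad 0<\vt(s)<\pi .
\]
This is where the hypothesis on $\bn$ is used. The frame and $\vt$ are fixed smooth functions of $s/\La$. So $\pa_sE_i=\Omega\times E_i$ with $\Omega=\sum\Omega_iE_i=O(\La^{-1})$.

The frame gives coordinates $(s,z,y)$ near $K$, and we call the sets $s=\mathrm{const}$ \emph{slices}. We extend the $E_i$ to be constant on slices, and take components with respect to them. Then
\[
E_1=h^{-1}(\pa_s-\Omega_1\pa_\theta),\qquad h=1+O(r/\La).
\]
Suppose that $\phi_y=0$ and that $X$ solves the extended Bogomolny equations on each slice. The only terms left in \eqref{KW} are those with a derivative along $E_1$. Thus
\begin{equation}\label{T}
|\KW(X)|\ls T(X):=|\iota_{E_1}F_A|+|\na_{E_1}\phi| .
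\end{equation}

\subsection{The Abelian Field}
An abelian pair with curvature $Bt_1$ and Higgs field $t_1\otimes(\bn+b)$ solves \eqref{KW} if $\mathcal A(B,b):=(B+\star db,\ d^*b)=0$. The Dirac monopole along $K$ is
\[
b_K(x,y)=\frac1\pi\sum_jk_j\oint_{K_j}\frac{dx'}{|x-x'|^2+y^2},\qquad B_K=-\star db_K ,
\]
where we identify vectors and one-forms. The form $b_K$ is harmonic, and it is coclosed because $K$ is closed. So $B_K$ is closed. Its pullback to $y=0$ vanishes off $K$, since $\pa_yb_K=0$ there. For the $x^1$-axis these formulas give $b_K=(k/R)\,dx^1$ and $B_K=d\alpha_k$.

\begin{lemma}\label{abelian}
There is a smooth pair $(B,b)$ on $\overline M\setminus K$ which equals $(d\alpha_k,\ kE_1/R)$ for $R\leq\rho$ and $(B_K,b_K)$ for $R\geq2\rho$. The form $B$ is closed and pulls back to zero on $y=0$, the form $b$ has no $dy$ component, and
\[
|b|\ls R^{-1},\qquad|\pa b|+|B|\ls R^{-2},\qquad|\mathcal A(B,b)|\ls\frac{\log\La}{\La R}.
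\]
\end{lemma}

\begin{proof}
Let $R\leq2\rho$, and compare $K$ with its tangent line at the nearest point. At arclength $s'$ from that point, the two integrands differ by $O(\La^{-1}(R+|s'|)^{-1})$, and their gradients by $O(\La^{-1}(R+|s'|)^{-2})$. Hence
\[
|b_K-kE_1/R|\ls\La^{-1}\log(\La/R),\qquad|\pa(b_K-kE_1/R)|+|B_K-d\alpha_k|\ls(\La R)^{-1}.
\]
We define $b$ by interpolating with $\chi(R/\rho)$.

The form $B'=B_K-d\alpha_k$ is closed and pulls back to zero on $y=0$. Its flux through a normal hemisphere is therefore independent of the radius, and so vanishes by the last estimate. Write the shell $\rho\leq R\leq2\rho$ as $Z\times S^2_+$. Contracting each hemisphere to its pole gives a one-form $\beta=O(\La^{-1})$ such that $B'-d\beta$ is pulled back from $Z$.

On the boundary $Z\times S^1$, the form $d\beta$ is then pulled back from $Z$, and $\oint_{S^1}\beta=0$. So $\beta=\bar\beta+d\eta$ there, where $\bar\beta$ is the average of $\beta$ over $S^1$ and $\eta=O(\rho/\La)$ has average zero. Extend $\eta$ to the hemispheres using a fixed cutoff in $y/R$. Then $\beta'=\beta-\bar\beta-d\eta$ is a primitive of $B'$. It is $O(\La^{-1})$ and pulls back to zero on $y=0$. On the shell we set $B=d\alpha_k+d\big((1-\chi(R/\rho))\beta'\big)$.
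\end{proof}

On $\{r>0\}$ define $\alpha=\int_0^y\iota_{\pa_y}B\,dy$. Then
\begin{equation}\label{alpha}
d\alpha=B,\qquad|\alpha|\ls\min(y/r^2,\,1/r),\qquad\alpha=k(y/R)\,d\theta\ \text{ for }R\leq\rho .
\end{equation}
The form $\alpha-k\,d\theta$ is smooth across $K\times\RP$.

\subsection{The Far Field}
We take $R_0$ so large that $|b|<1/10$ for $R\geq R_0$. For $|a-\bn|\leq1/10$ choose $\fr(a)\in SO(3)$, depending smoothly on $a$, with $\fr(a)a=|a|t_1$. We evaluate $m,f,g,\fr$ and the splitting $v=v^\parallel+v^\perp$ at the variable vector $a=\bn+b$. On $\{R\geq R_0,\ r>0\}$ define $\Xf$ by
\begin{equation}\label{far}
A=\alpha t_1-\chi(y)\,d\fr\,\fr^{-1},\qquad\phi(v)=\fr\big(fv^\parallel+(1-\chi(r))gv^\perp\big).
\end{equation}
We call this the \emph{singular gauge}. For $r\leq1$ the fields are multiples of $t_1$, so $\tau\cdot\Xf$ extends smoothly across $r=0$. This is the \emph{regular gauge}, defined for $r\leq\rho$. The section $t_1$ is the same in both gauges.

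\begin{lemma}\label{farlemma}
We have $|\KW(\Xf)|\ls|\mathcal A(B,b)|+R^{-2}e^{-y/2}$. For $R\leq\rho$ we have $T(\Xf)\ls(\La R)^{-1}$, and $A(E_1)=O(\La^{-1})$ in the regular gauge. The pair $\Xf$ is asymptotic to $V(\bn)$.
\end{lemma}

\begin{proof}
For $y\leq1$, apply the gauge transformation $\fr^{-1}$. The Higgs field becomes that of $V(a)$, and the connection becomes $\alpha\otimes a/m$. The terms of Nahm's equations cancel. What remains is $\pa_aV\cdot\pa b$, $[A,\phi]$ and $F_A$. Each is $O(R^{-2})$, because $\pa_aV=O(y)$ and $\alpha=O(y/R^2)$.

For $y\geq1$, the Higgs field is $t_1\otimes a+O(e^{-0.8y})$, smoothly in $a$. Nahm's equations cancel as before, except where $r\leq2$; there $y\asymp R$, so the error is admissible. The abelian terms give $\mathcal A(B,b)$. The others are bounded by $e^{-0.8y}(|\pa b|+|\alpha|1_{r\geq1})\ls R^{-2}e^{-y/2}$.

The same computations bound $T(\Xf)$, since for $R\leq\rho$ we have $|E_1b|+|\iota_{E_1}B|\ls(\La R)^{-1}$ and $|\alpha(E_1)|\ls y/(\La R)$. Also $\alpha_k(E_1)=O(\La^{-1})$.

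Finally, for fixed $\La$ we have $B=O(R^{-3})$ at infinity. Integrating along rays from infinity gives a primitive $\alpha'=O(R^{-2})$ which pulls back to zero on $y=0$. The periods of $\alpha-\alpha'$ lie in $2\pi\mathbb Z$. So $\alpha-\alpha'=d\Psi$ for a circle-valued $\Psi$ which vanishes at $y=0$, and $\Psi=O(yR^{-2})$ for bounded $y$. Then $\exp(\Psi t_1)\cdot\Xf$ approaches $\fr(\bn)\cdot V(\bn)$ as Definition \ref{definf} requires.
\end{proof}

\begin{lemma}\label{match}
On $2R_0\leq R\leq\rho$ there is a gauge transformation $\gamma$, smooth up to $y=0$ and with $E_1\gamma=O(\La^{-1})$, with the following property. On each slice $\gamma\cdot S_{\vt(s)}=\Xf+\Xi'$ in the regular gauge, where
\[
|\Xi'|\ls\ell^{-1/5}R^{-6/5},\qquad|E_1\Xi'|\ls\La^{-1}\ell^{-1/5}R^{-1}.
\]
\end{lemma}

\begin{proof}
In this region $a=\lambda E_1+cE_3$, with $\lambda$ as in Section 4. Compose the map $E_i\mapsto t_i$ with $\exp(\zeta(0)t_2)$. The result takes $a$ to $mt_1$, so it becomes $\fr(a)$ after a further rotation $\mathfrak h$ about $t_1$. This rotation is a smooth function of $s/\La$ and $1/R$. Put
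\[
\gamma=\mathfrak h\exp\big((1-\chi(r))\,\zeta\,\tau t_2\big).
\]
By Lemma \ref{hatS}(i) and \eqref{zeta}, $\gamma\cdot\hat S_\vt-\Xf=O(R^{-2})$ on each slice. Indeed, the further terms are of four kinds: $(\Theta-e^{ik\theta})$ times $g$ or $p$; terms containing $d\lambda$; terms of size $|\alpha|\zeta$ with $r\geq1$; and exponentially small terms on $r\leq2$.

All of these are smooth in $s/\La$, so their $s$-derivatives are $O(\La^{-1}R^{-2})$. Equivariance gives $|\pa_\theta\Xi'|\ls|\Xi'|$. The lemma now follows from \eqref{Xi}.
\end{proof}

The definition of $\Xf$ and Lemma \ref{match} also apply when $K$ is a straight line, with $\rho=\infty$.

\subsection{Gluing}
We only know that $S_\vt$ is Lipschitz in $\vt$. So in this subsection we replace it by its mollification in $\vt$ at scale $\La^{-2}$, taken in the triangular gauge. This preserves \eqref{Xi} and Lemma \ref{match} on $R\leq\rho$. The equations are quadratic, so it adds only $O(\La^{-4}\ell^{-2/5})$ to the right side of \eqref{T}.

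Extend the connection part of $\Xi'$ so that it annihilates $E_1$. On $R\geq2R_0$ take the pair
\[
\Xf+\chi(2R/\rho)\,\Xi' .
\]
On $R\leq4R_0$ take the pair which is $S_{\vt(s)}$ on each slice and has
\begin{equation}\label{A1}
A(E_1)=h^{-1}\big(k\Omega_1t_1+y\phi^W(\Omega)\big),
\end{equation}
where $\phi^W$ is the Higgs field of $W_k$. On the overlap, $\gamma$ identifies the two pairs except for the component $A(E_1)$, which we interpolate with $\chi(R/2R_0)$.

Call the result $\Xa$. It is a smooth pair with $\phi_y=0$ on an $SO(3)$ bundle over $M$, and it satisfies Definitions \ref{defNP} and \ref{definf}.

\begin{proposition}\label{error}
The error $\mathcal E=\KW(\Xa)$ satisfies $\|\mathcal E\|^2\ls\La^{-1/6}\log^2\La$. For $y\leq1$ we have $|\mathcal E|\ls R^{-1}y^{-1/5}+y^{-2/5}$.
\end{proposition}

\begin{proof}
First consider the pair which is $W_k$ on each slice and satisfies \eqref{A1}. Since $\pa_\theta\phi^W_i=k[t_1,\phi^W_i]$,
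\[
h\,\na_{E_1}\phi^W=\sum_i\Big(\phi_i^W\otimes(\Omega\times E_i)+[y\phi^W(\Omega),\phi_i^W]\otimes E_i\Big).
\]
This is homogeneous of degree $-1$ on each slice. Its pole along $y=0$ cancels, because there $y\phi^W:\RR^3\to\mathfrak g$ is a rotation. So it is $O((\La R)^{-1})$. The same bound holds for $\iota_{E_1}F_A$, since $y\phi^W$ is smooth and homogeneous of degree $0$.

The difference $S_\vt-W_k$ is $O(\ell^{-1/5})$, and its $E_1$-derivative is $O(\La^{-1}\ell^{-1/5})$. Hence the inner pair satisfies
\begin{equation}\label{Tbound}
T\ls\La^{-1}R^{-1}\ell^{-1/5}.
\end{equation}
By Lemmas \ref{farlemma} and \ref{match}, so does $\Xf+\Xi'$ on $2R_0\leq R\leq\rho$. The two values of $A(E_1)$ on the overlap differ by $O(\La^{-1})$, and $\iota_{E_1}F_A$ and $\na_{E_1}\phi$ are affine in $A(E_1)$. So \eqref{Tbound} survives the interpolation. It contributes $O(\rho/\La)$ to $\|\mathcal E\|^2$.

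For $R\geq\rho/2$, writing $\chi$ for $\chi(2R/\rho)$,
\[
\mathcal E=(1-\chi)\KW(\Xf)+\chi\,\KW(\Xf+\Xi')+O(\ell^{-2/5}R^{-11/5}1_{R\leq\rho}).
\]
The last term contributes $O(\La\rho^{-7/5})$. The first contributes $O(\rho\La^{-1}\log^2\La+\La\rho^{-2})$, by Lemmas \ref{abelian} and \ref{farlemma}. The mollification contributes $O(\La^{-4})$. Since $\rho=\La^{5/6}$, this proves the $L^2$ bound. The pointwise bound is contained in the same estimates.
\end{proof}

\section{The Linearized Operator}

The goal of this section is the following theorem.

\begin{theorem}\label{linear}
For large $\La$ the pair $\Xa$ is nondegenerate, and $\|\psi\|_{L^4}\ls\|L\psi\|$ with a constant independent of $\La$.
\end{theorem}

\subsection{The Model Knot}
We work on $\CC\times\RP$ in this subsection and the next. Put $\varpi=\min(R,y/\epsilon)$, so that $\varpi\asymp y$. For $W_k$ and small $\epsilon$,
\begin{equation}\label{scalar}
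\|\bd v\|^2=\|\na v\|^2\geq\tfrac32\big\||d\log\varpi|\,v\big\|^2,\qquad v\in\Cc(\mathfrak g_\CC).
\end{equation}
To see this, note that the Hardy inequality for a half-space gives $\|\na_Av\|^2\geq\frac94\|v/R\|^2$. Since $\sum|[t_i,v]|^2=2|v|^2$, we also have $\sum|[\phi_i,v]|^2\geq\frac32|v|^2/y^2$ where $y<\epsilon R$. The same proof gives \eqref{scalar} for $S_\vt$ on any bounded set, with $\epsilon$ depending on the set.

\begin{proposition}\label{model}
For $W_k$, $k\geq0$, we have $\|\na\psi\|\ls\|L'\psi\|$ on $\Cc$.
\end{proposition}

\begin{proof}
The curvatures $F_{jk}$ are $O(y^{-2})$. By \eqref{weitz} and \eqref{split}, it is enough to show that $\|\xi/y\|\ls\|\omega\|+\|\bd^*\xi\|$, where $\omega=\bd\xi$.

\emph{Step 1. There is a section $u$ with $u/y^2\in L^2$ and $\|(\xi-\bd u)/y\|\ls\|\omega\|$.} We use the holomorphic frame. There $\MD_1=2\bpa$, $\MD_3=\pa_y$, and $\MD_2v=-z^kv^0t_++2z^kv^-t_0$. The norms of $t_+,t_0,t_-$ are comparable to $(yR^k)^{-1}$, $1$ and $yR^k$. Define
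\[
v^+=\int_0^y\xi_3^+,\qquad v^0=\int_0^y\xi_3^0,\qquad v^-=-\int_y^\infty\xi_3^-,\qquad\eta=\xi-\bd v .
\]
Then $\eta_3=0$ and $\pa_y\eta_j=\omega_{3j}$.

The components $\eta_1^+,\eta_1^0,\eta_2^+$ vanish for small $y$, and their weights are nonincreasing in $y$. The components $\eta_1^-,\eta_2^-$ vanish for large $y$, and $R^k$ is nondecreasing in $y$. These five components therefore satisfy the required bound, by the one-dimensional Hardy inequalities
\[
\Big\|y^{-1}\int_0^yF\Big\|\leq2\|F\|,\qquad\Big\|\int_y^\infty F\Big\|\leq2\|yF\| .
\]

The remaining component $F=\eta_2^0$ has bounded support and is smooth up to $y=0$. It satisfies $\pa_yF=\omega_{32}^0$ and $2\bpa F=\omega^0_{12}+2z^k\eta_1^-$. We have just bounded $\|R^k\eta_1^-\|$, and $\|\pa_zF\|=\|\bpa F\|$. So $\|dF\|\ls\|\omega\|$. Hardy's inequality in $\RR^3$, applied after reflection, gives $\|F/R\|\ls\|\omega\|$. Now set
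\[
u=v+(1-\chi(r/y))\frac F{2z^k}\,t_- .
\]
This replaces $\eta_2^0$ by $\chi(r/y)F$, which is supported where $y\asymp R$. It changes $\eta_1$ and $\eta_3$ by terms of norm $O(y|dF|+y|F|/R)$. This proves the bound.

For small $y$ we have $u=\chi(r/y)v^-t_-$, which is $O(y)$ and supported in $r\leq2y$. For large $y$, $u$ is bounded with bounded support in $z$. So $u/y^2\in L^2$.

\emph{Step 2.} Put $\xi'=\xi-\bd u$ and $\tilde u=u/\varpi$. Then $\tilde u/y$ and $\bd\tilde u$ are in $L^2$, so \eqref{scalar} extends to $\tilde u$ by cutoffs with gradient $O(1/y)$. Therefore
\begin{align*}
\tfrac13\|\bd\tilde u\|^2&\leq\|\bd\tilde u\|^2-\big\||d\log\varpi|\,\tilde u\big\|^2=\mathrm{Re}\langle\bd u,\bd(\tilde u/\varpi)\rangle\\
&=\mathrm{Re}\langle\bd^*\xi,\tilde u/\varpi\rangle-\mathrm{Re}\langle\xi',\bd(\tilde u/\varpi)\rangle\ls\big(\|\bd^*\xi\|+\|\xi'/y\|\big)\|\bd\tilde u\| .
\end{align*}
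Since $\|\bd u/y\|\ls\|\bd\tilde u\|$, the proposition follows.
\end{proof}

We have $S_\vt-W_k=O(\ell^{-1/5})$, and $\ell^{-1/5}\leq\epsilon/y+C_\epsilon$. So for $S_\vt$, with any $k\geq0$,
\begin{equation}\label{garding}
\|\psi/y\|+\|\na\psi\|\ls\|L'\psi\|+\|\psi\|,\qquad\psi\in\Cc .
\end{equation}
By \eqref{split}, the same holds for $L$ on $M$.

\subsection{A Vanishing Theorem}
The next two results concern $S_\vt$, with $k\geq0$. They assume nothing at $y=0$ beyond square integrability.

\begin{lemma}\label{liou0}
If $\na^*\na v=0$ and $\int_{R<T}|v|^2=O(T^4)$ as $T\to\infty$, then $v=0$.
\end{lemma}

\begin{proof}
Let $\eta$ be a cutoff with compact support in the closed half-space. For $0<t'<t$ put $\kappa=\eta\,(\min(\varpi,t)-t')_+/t$. The equation gives
\[
\|\na(\kappa v)\|=\big\||d\kappa|v\big\|\leq I_t+\big\||d\eta|v\big\|,\qquad I_t:=t^{-1}\big\||d\varpi|\,\eta v\big\|_{L^2(\varpi<t)}<\infty .
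\]
Apply \eqref{scalar} to $\kappa v$ and let $t'\to0$. This yields $\sqrt{3/2}\,I_t\leq I_t+\||d\eta|v\|$. So $\|\na(\kappa v)\|$ is bounded independently of $t$ and $t'$, and $\eta|v|\in H^1_0$.

The subharmonic function $|v|$ therefore remains subharmonic when extended by zero to $\RR^3$. The mean value inequality gives $|v|\ls\jR^{1/2}$, and then $v=0$ by the Phragm\'en--Lindel\"of theorem for a half-space.
\end{proof}

\begin{proposition}\label{liou}
If $L'\psi=0$ and $\int_{R<T}|\psi|^2=O(T^2)$ as $T\to\infty$, then $\psi=0$.
\end{proposition}

\begin{proof}
Write $\psi=(\sigma,\xi)$. Then $\na^*\na\sigma=0$, so $\sigma=0$ by the lemma. Hence $\bd\xi=\bd^*\xi=0$. We shall show that $\xi=\bd v$ for a section $v$ to which the lemma applies.

We use the holomorphic frame, in which
\[
\MD_2v=[\Phi_0,v]=(cv^+-z^kv^0)t_++2z^kv^-t_0-cv^-t_- .
\]
For $y\leq2$ the quantities $G_\vt$, $\hat u-U_k$ and $e^{\hat u}\hat w$ are bounded. So in this strip, uniformly in $z$,
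\begin{equation}\label{norm}
|v|\asymp(yR^k)^{-1}|v^+|+|v^0|+yR^k|v^-| .
\end{equation}

Since $\bd\xi=0$, the function $\Tr(\Phi_0\xi_2)=\frac c2\xi_2^0+z^k\xi_2^-$ is holomorphic and independent of $y$. It is $O(|\xi|)$ for $y\geq1$, so it vanishes by the growth assumption. Define
\[
v^-=-\xi_2^-/c,\qquad v^0=\int_0^y\xi_3^0,\qquad v^+=\int_0^y\xi_3^+ .
\]
The integrals exist in $L^2_{\mathrm{loc}}$ by \eqref{norm}. The distribution $\eta=\xi-\bd v$ satisfies $\bd\eta=0$, and $\eta_2^-=\eta_2^0=\eta_3^0=\eta_3^+=0$. The $t_-$ component of $\pa_y\eta_2=[\Phi_0,\eta_3]$ gives $\eta_3^-=0$. So $\eta_3=0$, and $\eta$ is independent of $y$.

Now $\eta_2^+=\xi_2^+-cv^++z^kv^0$ and $\eta_1^+=\xi_1^+-2\bpa v^+$. Average these identities over $0<y<t$ and let $t\to0$. The averages of $\xi_j^+$ tend to zero in $L^2_{\mathrm{loc}}(\CC)$ by \eqref{norm}, and so do those of $v^+$ and $v^0$. Hence $\eta_2=0$ and $\eta_1^+=0$.

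The equation $[\Phi_0,\eta_1]=2\bpa\eta_2=0$ then gives $\eta_1^-=0$ and $z^k\eta_1^0=0$. So $\eta_1^0=\xi_1^0-2\bpa v^0$ is supported at $z=0$. It also lies in $H^{-1}_{\mathrm{loc}}(\CC)$, so it vanishes. Thus $\xi=\bd v$, and $\na^*\na v=\bd^*\xi=0$.

It remains to estimate $v$. By \eqref{norm}, $\int_0^2|v|^2dy\ls\int_0^2|\xi|^2dy$ for almost every $z$. For $y\geq1$ the field $\Phi$ is bounded and has eigenvalues $\pm c/2\neq0$. So $|v|\ls|[\Phi,v]|+|\Tr(\Phi v)|$ there. Moreover $[\Phi,v]=\xi_2$ and $\pa_y\Tr(\Phi v)=\Tr(\Phi\xi_3)$. Therefore $\int_0^T|v|^2dy\ls T^2\int_0^T|\xi|^2dy$ for $T\geq2$, and Lemma \ref{liou0} gives $v=0$.
\end{proof}

\subsection{Estimates away from the Knot}
In this subsection $K$ is either the dilated link or a straight line, and $V=\fr(\bn)\cdot V(\bn)$. Let $\Pi\psi$ be the component of $\psi$ along $t_1$, and let $\psi^\perp=\psi-\Pi\psi$. For $R_1\geq1$ put
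\[
\psi^\sharp=|\psi^\perp|+|\psi|/y,\qquad\mathcal N(\psi)=\|\psi^\sharp/(r+R_1)\| .
\]
Constants in this subsection are independent of $R_1$.

\begin{lemma}\label{vac}
If $\psi\in\Cc(M)$ is supported in $R\geq R_1$, then
\[
\|\psi/R\|+\|\psi\|_{L^4}+R_1^{1/2}\mathcal N(\psi)\ls\|L_V\psi\| .
\]
\end{lemma}

\begin{proof}
Write $L_V=\sum_{i=1}^3\Gamma_i\pa_i+L_0$, where $L_0=\Gamma_y(\pa_y+\mathsf M(y))$. The two parts anticommute, so
\[
\|L_V\psi\|^2=\|\pa_x\psi\|^2+\|L_0\psi\|^2 .
\]
As $y\to\infty$, $\mathsf M=\mathsf M_\infty+O(e^{-y})$, where $\mathsf M_\infty$ is symmetric and $\mathsf M_\infty^2=1-\Pi$. By Levinson's theorem on asymptotic integration, there is a matrix $J(y)$ on $[1,\infty)$ with $J'=J\mathsf M$ and $J=\Pi+O(e^{-y/2})$. Since $\pa_y(J\psi)=J(\pa_y+\mathsf M)\psi$, we get $\|d(J\psi)\|_{L^2(y\geq1)}\ls\|L_V\psi\|$.

On a half-space, with no boundary condition, we have the Sobolev inequality and the Hardy inequality for the distance to a curve, which has codimension three. Both are scale invariant, and so uniform in $\La$. Hence, with norms taken over $y\geq1$,
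\begin{equation}\label{massless}
\|d(J\psi)\|+\|J\psi\|_{L^4}+\|J\psi/R\|\ls\|L_V\psi\| .
\end{equation}

For fixed $x$ put $N_1=\|L_0\psi\|_{L^2(\RP)}$, $N_2=\|J\psi\|_{L^2([1,2])}$ and $N_3=\|\psi\|_{L^2(\RP)}$. We claim that
\begin{equation}\label{oned}
\int_0^\infty\big(|\pa_y\psi|^2+(\psi^\sharp)^2\big)\,dy\ls N_1^2+N_2^2 .
\end{equation}
First, this holds if $N_2$ is replaced by the $L^2$ norm of $\psi$ on a large compact subinterval of $\RP$. Near $y=0$ that follows from \eqref{garding} with $k=0$, using wide cutoffs in $z$. Near infinity it follows from Hardy's inequality and the identity $\|(\pa_y+\mathsf M_\infty)\psi\|^2=\|\pa_y\psi\|^2+\|\psi^\perp\|^2$.

So if \eqref{oned} failed, compactness would give a nonzero $\psi(y)$ with $L_0\psi=0$, $\psi^\sharp\in L^2$ and $J\psi=0$. The last condition gives $|\Pi\psi|\ls e^{-y/2}|\psi|$, so $\psi\in L^2(\RP)$. Choose coordinates in which $\bn$ is not along the $x^1$-axis. Then $\psi$ contradicts Proposition \ref{liou} with $k=0$. This proves the claim.

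With $t=r+R_1$, the trace inequality in $y$ gives
\[
t^{-1}N_2^2\ls\int_1^{1+t}\big(|\pa_y(J\psi)|^2+t^{-2}|J\psi|^2\big)\,dy ,
\]
and $R\ls t$ on this interval. Multiply \eqref{oned} by $t^{-2}$ and integrate in $x$. Using \eqref{massless}, we obtain $\mathcal N(\psi)^2\ls R_1^{-1}\|L_V\psi\|^2$.

Let $\tilde\psi=|\psi^\perp|+|\psi|/(1+y)\leq\psi^\sharp$. Then $|\psi|\ls|J\psi|1_{y\geq1}+\tilde\psi$. Since $r+R_1\leq2R$ on the support of $\psi$, the bound for $\|\psi/R\|$ follows. Finally, for fixed $x$,
\[
\int_0^\infty\tilde\psi^4\,dy\ls\|\tilde\psi\|_{L^2}^3\|\tilde\psi\|_{H^1}\ls N_3^3N_1+N_2^4 .
\]
This follows from \eqref{oned}, by treating the cases $N_1\geq N_2$ and $N_1<N_2$ separately. On $\RR^3$ we have $\|N_3\|_{L^6}\ls\|\pa_x\psi\|$, $\|N_1\|_{L^2}=\|L_0\psi\|$ and $\|N_2\|_{L^4}\ls\|J\psi\|_{L^4}$. This gives the $L^4$ bound.
\end{proof}

\begin{proposition}\label{outer}
Let $X=\Xf+O(\ell^{-1/5}R^{-6/5})$. There is an $R_1$, independent of large $\La$, such that $\|\psi/R\|+\|\psi\|_{L^4}\ls\|L_X\psi\|$ for all $\psi\in\Cc$ supported in $R\geq R_1$.
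\end{proposition}

\begin{proof}
Write $L=L_{\Xf}$. Put $\psi_2=\chi(8r/R_1)\psi^\perp$ and $\psi_1=\psi-\psi_2$. Where $r\leq R_1/4$ and $R\geq R_1$, we have $y\geq R_1/2$, and $\Xf$ is abelian up to $O(e^{-y/2})$. So
\[
\|L\psi_1\|+\|L\psi_2\|\ls\|L\psi\|+\mathcal N(\psi).
\]
In the same region the curvatures are $O(R_1^{-2})$ and $\sum|[\phi_i,\psi_2]|^2\geq\frac12|\psi_2|^2$. For large $R_1$, \eqref{weitz} gives $\|\na\psi_2\|+\|\psi_2\|\ls\|L\psi_2\|$.

The section $\psi_1$ is smooth in the singular gauge, since $\psi_1^\perp=0$ for $r\leq R_1/8$. In that gauge
\[
\Xf-V=(\alpha t_1,\ t_1\otimes b)+O\big(e^{-y/2}/(\ell R)\big).
\]
The first term acts only on $\psi_1^\perp$. So \eqref{alpha} gives $\|(L-L_V)\psi_1\|\ls\mathcal N(\psi)$. We also have $\|(L_X-L)\psi\|\ls\mathcal N(\psi)+R_1^{-1/5}\|\psi/R\|$. Applying Lemma \ref{vac} to $\psi_1$ and adding the estimate for $\psi_2$, we find
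\[
\|\psi/R\|+\|\psi\|_{L^4}+R_1^{1/2}\mathcal N(\psi)\ls\|L_X\psi\|+\mathcal N(\psi)+R_1^{-1/5}\|\psi/R\| .
\]
For large $R_1$ the last two terms can be absorbed.
\end{proof}

\subsection{The Straight Strand}

\begin{proposition}\label{straight}
For $S_\vt$, with $k\geq0$, we have $\|\psi/R\|\ls\|L\psi\|$ on $\Cc(M)$, uniformly in $\vt$. Moreover $L$ is essentially self-adjoint on $\Cc(M)$.
\end{proposition}

\begin{proof}
By Lemma \ref{match}, Proposition \ref{outer} applies to $S_\vt$. Using wide cutoffs in $x^1$, its estimate for $\psi/R$ also holds for $L'$ on $\CC\times\RP$. Together with \eqref{garding}, this gives
\[
\|\psi/R\|\ls\|L'\psi\|+\|\psi\|_{L^2(R\leq2R_1)}.
\]
Suppose that $\|\psi_j/R\|=1$ and $L'\psi_j\to0$, with parameters $\vt_j\to\vt$. By \eqref{garding} and Rellich's theorem, a subsequence converges in $L^2$ on bounded sets, up to $y=0$. The limit is nonzero by the last inequality. It solves $L'\psi=0$ and has $\psi/R\in L^2$, which contradicts Proposition \ref{liou}. So $\|\psi/R\|\ls\|L'\psi\|$, and the estimate on $M$ follows from \eqref{split}.

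By Proposition \ref{liou}, $L'(\Cc)$ is dense in $L^2$. Let $\psi$ and $L'\psi$ be in $L^2$, and choose $\psi_j\in\Cc$ with $L'\psi_j\to L'\psi$. Then $\psi_j/R$ converges in $L^2$, and its limit is $\psi/R$, again by Proposition \ref{liou}. So $\chi(R/T)\psi_j\to\chi(R/T)\psi$ in the graph norm. Letting $T\to\infty$ shows that $L'$ is essentially self-adjoint.

The same is then true of its bounded symmetric perturbations $L'+it\Gamma_1$, $t\in\RR$. By Fourier transform in $x^1$, the equations $L\psi=\pm i\psi$ have no nonzero $L^2$ solution. So $L$ is essentially self-adjoint.
\end{proof}

\subsection{The Global Estimate}
Now let $L=L_{\Xa}$. Near a point of $K$ we use the coordinates $(s,z,y)$, the frame $E_i$ and the triangular gauge, and we conjugate by $h^{1/2}$. Then $L$ is symmetric for the flat measure, and we can compare it with the operator $L_S$ of the straight strand at that point. Near a boundary point off $K$ we compare it with the strand for $k=0$, in a gauge where the two Nahm poles agree. We obtain
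\begin{equation}\label{compare}
|(L-L_S)\psi|\leq o(1)\,\big(|\na\psi|+|\psi|/y\big)
\end{equation}
in each of two situations:
\begin{itemize}
\item[(a)] on a half-ball of fixed radius about a point of $K$, as $\La\to\infty$, uniformly in the point;
\item[(b)] for fixed $\La$, on a half-ball about any boundary point, as its radius tends to zero.
\end{itemize}
Indeed, in (a) the quantities $h-1$, $\Omega$, $A(E_1)$ and the variation of $\vt$ are $O(\La^{-1})$. In (b) the leading coefficients agree at the centre, and the fields differ by $O(y^{-1/5})$.

\begin{lemma}\label{local}
Each boundary point has a half-ball neighbourhood $U$ such that $\|\na\psi\|\ls\|L\psi\|$ for $\psi\in\Cc(U)$. If $\psi$ and $L\psi$ are in $L^2$ and $\psi$ is supported in $U$, then $\psi$ is a limit of elements of $\Cc$ in the graph norm.
\end{lemma}

\begin{proof}
The estimate follows from \eqref{garding} and \eqref{compare}, since $\|\psi\|=o(1)\|\psi/y\|$ on small half-balls. Let $\eta$ be a cutoff with small support which equals $1$ near $\overline U$. By the same two inequalities, the symmetric operator $\eta(L-L_S)\eta$ has relative bound less than $1$ with respect to $L_S$. By the Kato--Rellich theorem, $L_S+\eta(L-L_S)\eta$ is essentially self-adjoint. It equals $L$ near $\overline U$. So we may approximate $\psi$ in its graph norm, and then cut the approximants off within $\{\eta=1\}$.
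\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Given $\epsilon>0$, choose functions with $\chi_0^2+\sum_{j\geq1}\chi_j^2=1$ and $\sum_{j\geq0}|d\chi_j|^2\leq\epsilon^2/R^2$, as follows. The function $\chi_0$ varies slowly in $\log R$; it vanishes for $R\leq R_1$ and equals $1$ for $R\geq R_2(\epsilon)$. The others are obtained by cutting $(1-\chi_0^2)^{1/2}$ into long pieces in $s$. Their supports have diameter bounded in terms of $\epsilon$ alone.

By Proposition \ref{straight} and \eqref{garding}, $\|\na(\chi_j\psi)\|\leq C_\epsilon\|L_S(\chi_j\psi)\|$ for $j\geq1$. So by \eqref{compare}, for large $\La$,
\[
\|\chi_j\psi/R\|\leq C\|L(\chi_j\psi)\|,\qquad\|\chi_j\psi\|_{L^4}\leq C_\epsilon\|L(\chi_j\psi)\| ,
\]
with $C$ independent of $\epsilon$. Proposition \ref{outer} gives the same for $j=0$. By \eqref{ims},
\[
\|\psi/R\|^2\leq C^2\big(\|L\psi\|^2+\epsilon^2\|\psi/R\|^2\big).
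\]
We fix $\epsilon=1/(2C)$ and obtain $\|\psi/R\|\ls\|L\psi\|$. Then
\[
\textstyle\|\psi\|_{L^4}^2\leq\sum\|\chi_j\psi\|^2_{L^4}\ls\sum\|L(\chi_j\psi)\|^2\ls\|L\psi\|^2 .
\]

Finally, let $\psi\in L^2$ be orthogonal to $L(\Cc)$, so that $L\psi=0$. Put $\eta_T=\chi(|(x,y)|/T)$. By Lemma \ref{local}, interior regularity and a partition of unity, $\eta_T\psi$ is a limit of elements of $\Cc$ in the graph norm. So $\|\eta_T\psi\|_{L^4}\ls\|L(\eta_T\psi)\|\ls T^{-1}\|\psi\|$. Letting $T\to\infty$ gives $\psi=0$.
\end{proof}

\section{Existence of Solutions}

\begin{proof}[Proof of Theorem \ref{main}]
We have $\|Q(\psi,\psi')\|\ls\|\psi\|_{L^4}\|\psi'\|_{L^4}$. By Theorem \ref{linear} and Proposition \ref{error}, for large $\La$ the map
\[
\psi\longmapsto-L^{-1}\big(\mathcal E+Q(\psi,\psi)\big)
\]
is a contraction of a small ball in $\mathcal H$. Its fixed point solves \eqref{pert}, and
\begin{equation}\label{small}
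\|\psi\|_{L^4}\ls\La^{-1/12}\log\La .
\end{equation}
So $X_o=\Xa+\psi$ solves \eqref{KW}. It is smooth by elliptic regularity.

\emph{Boundary conditions.} Here $\La$ is fixed and constants may depend on it. Let $U_t$ be a small half-ball of radius $t$ about a boundary point, and put $I(t)=\int_{U_t}|\psi|^2/y^2$. This is finite by Lemma \ref{local}. Take a cutoff $\eta$ which equals $1$ on $U_t$ and is supported in $U_{2t}$, with $|d\eta|\ls1/t$. Note that $1/t\leq2/y$ on $U_{2t}$. Lemma \ref{local} and the pointwise bound on $\mathcal E$ give
\[
I(t)+\|\eta\psi\|_{L^4}^2\ls\|L(\eta\psi)\|^2\ls I(2t)-I(t)+t^{8/5}+\|\psi\|^2_{L^4(U_{2t})}\|\eta\psi\|^2_{L^4}.
\]
For small $t$ the last term is absorbed. The usual hole-filling argument then gives $I(t)\leq\kappa I(2t)+Ct^{8/5}$ with $\kappa<1$. By iteration, $I(t)+\|\psi\|_{L^4(U_t)}^2\ls t^{2\epsilon}$ for some $\epsilon\in(0,\frac12)$, locally uniformly in the boundary point.

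Now rescale an interior ball of radius $\ell/2$ to unit size. There $\Xa$ has bounded derivatives, and $\psi$ is small in $L^4$. Elliptic estimates bound $\ell|(\ell\pa)^j\psi|$ by the local $L^4$ norm of $\psi$ and a rescaled $C^{j}$ norm of $\ell^2\mathcal E$. By Proposition \ref{error} and interpolation, the latter is $O(y^{1/2})$ near the boundary. It also tends to zero at infinity. So $(y\pa)^j\psi=O(y^{-1+\epsilon})$ locally, and $\ell|\psi|\to0$ at infinity. Thus $X_o$ satisfies Definitions \ref{defNP} and \ref{definf}.

\emph{Nondegeneracy.} On flat space, \eqref{KW} implies $\na^*\na\phi_y=0$. So $|\phi_y|$ is subharmonic. It lies in $L^4$, and locally in $H^1_0$, so $\phi_y=0$. The operator $L_{X_o}-L$ has order zero and size $O(|\psi|)$. By \eqref{small} it is small as a map $\mathcal H\to L^2$. Hence $X_o$ is nondegenerate.

\emph{Inequivalence.} Scale back, so that $K$ is the original link and the vacuum is $V(\La\bn)$. The $L^4$ norm of a one-form is scale invariant. So as $\La\to\infty$,
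\[
\phi-t_1\otimes(\La\bn+b_K)\longrightarrow0\quad\text{in }L^4_{\mathrm{loc}}(M).
\]
The gauge invariant one-form $\La^{-1}\langle\phi,\phi(\bn)\rangle-\La\bn$ therefore tends to $b_K+b_K(\bn)\bn$ in $L^2_{\mathrm{loc}}(M)$. This limit determines $b_K$, and hence the orientation. So the $2^N$ solutions are inequivalent for large $\La$.
\end{proof}

\section{Instanton Numbers}

Compactify $M$ to a closed ball by adding $\{y=0\}$ and a hemisphere at infinity. Let $X$ and $X'$ satisfy the same boundary conditions. The gauges in Definitions \ref{defNP} and \ref{definf} identify their bundles over the boundary sphere $S^3$.

Along $y=0$ this identification is unique, because a Nahm pole has trivial stabilizer in $SO(3)$. It extends across $K$ even if the orientations differ, since reversing the line changes $W_k$ by a constant gauge transformation with $t_1\mapsto-t_1$. At infinity it is ambiguous only by maps to a circle, and these do not affect $\pi_3$. Trivializing both bundles over the ball, we obtain an element of $\pi_3(SO(3))=\mathbb Z$. This is the difference $P(X')-P(X)$ of the instanton numbers of \cite{W}. Its overall sign depends on the choice of a generator.

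\begin{proof}[Proof of Theorem \ref{inst}]
Let $o'$ be obtained from $o$ by reversing $K_1$, and write $k=k_1$. It is enough to show that
\begin{equation}\label{diff}
P(X_{o'})-P(X_o)=-k\Big(\rot(K_1)+\sum_{j\neq1}k_j\lk(K_1,K_j)\Big).
\end{equation}
Since $\ell|\psi|\to0$ on approach to $S^3$, we may compute with the approximate solutions.

The adjoint bundle of $X_o$ has a unit section $\sigma$ over the closed ball. It is $t_1$ in the triangular gauge near $K$, and $t_1$ in the gauges of $\Xf$. We join the two by scaling the angle $\zeta$ in $\gamma$. On $\{y=0\}\setminus K$, the Nahm pole identifies the adjoint bundle with $T\RR^3$. After a homotopy, $\sigma$ equals $\bn$ outside a tube around $K$. Along each radius of the tube it turns at constant speed about $E_2$, from $E_1$ at the centre to $\bn$ at the edge.

The section $\sigma'$ for $o'$ is the same on $S^3$, except in the tube of $K_1$, where it starts from $-E_1$. In particular $\sigma'=-\sigma$ exactly on $K_1$.

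Choose a unit section $\xi$ of $\sigma^\perp$ over the ball. The map $SO(3)\to S^2$ is an isomorphism on $\pi_3$, and $\sigma'$ extends over the ball of $X_{o'}$. So the left side of \eqref{diff} is the Hopf invariant of $\sigma':S^3\to S^2$, written in the frame $(\sigma,\xi,\sigma\times\xi)$.

In the punctured tubes, $E_2$ is a unit section of $\sigma^\perp$. Let $\Psi$ be the angle from $\xi$ to $E_2$, where $\sigma^\perp$ is oriented by $\sigma$. In the triangular gauge $E_2$ is $\tau t_2$. So $\Psi$ has degree $k_j$ on the meridian of $K_j$. Let $\mathsf m$ be the meridian of $K_1$, and let $\mathsf l$ be the longitude $\theta=\mathrm{const}$. Put $w=\lk(\mathsf l,K_1)$, and let $n$ be the degree of $\Psi$ on $\mathsf l$.

In the punctured tube of $K_1$, the projection of $\sigma'$ to $\sigma^\perp$ is a positive multiple of $\sigma\times E_2$. The angle between $\sigma'$ and $\sigma$ is a monotone function of $r$. So the regular fibres of $\sigma'$ are the curves on which $r$ and $\Psi$ are constant. They have class $k\mathsf l-n\mathsf m$. A fibre of smaller radius is homologous to $kK_1$ in the complement of a fibre of larger radius. Their linking number is the Hopf invariant, which is therefore
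\[
k(kw-n).
\]

It remains to find $n$. Fix a constant unit vector $\xi_0\perp\bn$. The angle from $\xi$ to $\xi_0$ is defined on the whole exterior of the link, and has degree $k_j$ on the $j$th meridian. So its degree on $\mathsf l$ is $kw+\sum_{j\neq1}k_j\lk(K_1,K_j)$. The vector $E_2$ is a positive multiple of $\bn\times E_1$, so the angle from $\xi_0$ to $E_2$ has degree $\rot(K_1)$ on $\mathsf l$. Hence
\[
n=kw+\sum_{j\neq1}k_j\lk(K_1,K_j)+\rot(K_1),
\]
which gives \eqref{diff}.
\end{proof}

\end{document}
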